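\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem*{main*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C\mkern1mu P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gT}{\mathsf{T}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ml}{\langle}
\newcommand{\mr}{\rangle}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\sh}{sh}

\begin{document}

\title[Flat planes that cannot be removed]{Cheeger's metric on $\CP^2\#\CP^2$ cannot be deformed to positive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In the classification of positively curved homogeneous spaces, for which Wilking and Ziller \cite{WZ} gave a complete proof, almost every candidate is excluded by exhibiting a flat plane. It has recently become clear that such planes can disappear once the symmetry is given up. Brendle and Hung \cite{BH} constructed positive sectional curvature on $\Sph^2\times\Sph^2$. This was followed by $\Sph^2\times\Sph^3$ and $\Sph^3\times\Sph^3$ \cite{GFL1,GFL2}, by $\Sph^7\times\Sph^7$ \cite{LP}, and by circle bundles over $\Sph^2\times\Sph^2$ \cite{Ot}. The method is to deform a classical metric through metrics with $\sec\ge0$ until few flat planes are left, and then to remove these by a perturbation.

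One may therefore ask whether, on a closed simply connected manifold, every metric with $\sec\ge 0$ can be deformed through such metrics to one with $\sec>0$. We show that the answer is no, already in dimension four.

\begin{main*}
Let $\cR$ be the space of smooth metrics of non-negative sectional curvature on $\CP^2\#\CP^2$, with the $C^\infty$ topology. There is an open and closed subset $\cR_0\subset\cR$, invariant under diffeomorphisms, such that
\begin{enumerate}
\item[a)] $\cR_0$ contains every metric in $\cR$ with an effective isometric action of a two-torus;
\item[b)] for every metric in $\cR_0$, each point lies on an immersed flat totally geodesic Klein bottle.
\end{enumerate}
\end{main*}

Part a) applies to the metric which Cheeger \cite{Ch} obtained by gluing two disc bundles, and to Totaro's biquotient metric on $(\Sph^3\times\Sph^3)/\gT^2$ \cite{To}. The metrics in $\cR_0$ are not assumed to have any symmetry. Recall that a metric is called quasi-positively curved if $\sec\geq0$ and all planes at some point have positive curvature.

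\begin{cor*}
The connected component of Cheeger's metric in $\cR$ contains no metric of positive, or even quasi-positive, curvature. No metric in this component is a $C^\infty$ limit of such metrics. In particular, either $\CP^2\#\CP^2$ admits no metric of quasi-positive curvature, or its moduli space of non-negatively curved metrics is disconnected.
\end{cor*}

We do not decide which alternative holds. To our knowledge, this is the first closed simply connected manifold of dimension at least two on which a whole component of the space of non-negatively curved metrics is known to contain no positively curved metric. By contrast, any such metric can be deformed to positive Ricci curvature \cite{BW}.

The earlier obstructions we know of are of three kinds. Berger \cite{Be} observed that a flat totally geodesic torus prevents the curvature from becoming positive to first order, and Bourguignon, Deschamps and Sentenac \cite{BDS} studied higher order variations of product metrics. These results concern curves of metrics near their initial point. Next, Synge's second variation argument rules out positive curvature on Wilking's almost positively curved examples with non-trivial fundamental group \cite{Wi}. Through Klingenberg's injectivity radius estimate \cite{Kl} it also shows that some individual metrics are not limits of positively curved ones. An example is the product of two Berger $3$-spheres with short fibers, which nevertheless can be deformed to positive curvature by \cite{GFL2}. Finally, Hsiang and Kleiner \cite{HK} showed that $\CP^2\#\CP^2$ has no positively curved metric with an isometric circle action; see \cite{SY,GW} for non-negative curvature.

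The starting point of the proof is the familiar fact that the orbit space of a torus invariant metric in $\cR$ is a flat rectangle. We show that this rectangle survives when the torus does not. For a nearby metric we rebuild it from each of its four corners, using distance functions. The failure of the four pieces to fit together is measured by functions on a torus. They satisfy an elliptic system, because the four isotropy circles of $\CP^2\#\CP^2$ are pairwise transverse, and non-negative curvature then forces them to vanish.

In section~\ref{sec:rect} we define $\cR_0$ and prove everything except that it is open. Section~\ref{sec:lin} treats the elliptic system and section~\ref{sec:charts} the geometry at the corners. Openness is proved in section~\ref{sec:open}.

\section{Rectangular metrics}\label{sec:rect}

Throughout, $M=\CP^2\#\CP^2$, $\gT=\R^2/2\pi\Z^2$, and
\[
e_1=(1,0),\qquad e_2=(0,1),\qquad e_3=(1,2),\qquad e_4=(1,1).
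\]
We regard the $e_j$ also as vector fields on $\gT$. Let $R=[0,a]\times[0,b]$, with coordinates $(s,t)$. Its sides $s=0$, $t=0$, $s=a$, $t=b$ are numbered $1,2,3,4$, and $\rho_j$ denotes the distance from side $j$. The corners are labeled $c=jl$ with $j\in\{1,3\}$ and $l\in\{2,4\}$. At each corner $e_j,e_l$ is a basis of $\Z^2$, and we write $\theta=\theta_je_j+\theta_le_l$ for $\theta\in\gT$.

\begin{defn*}
A metric on $M$ is \emph{rectangular} if there are $a,b>0$, a surjective map $\Phi\colon\gT\times R\to M$, points $p_c\in M$ and real linear isometries $\iota_c\colon\C^2\to T_{p_c}M$ such that each $\Phi(\theta,\cdot)$ preserves distances, and
\begin{equation}\label{rect}
\Phi(\theta,\cdot)=\exp_{p_c}\iota_c\bigl(\rho_je^{i\theta_j},\rho_le^{i\theta_l}\bigr)\qquad\text{for all four corners }c=jl .
\end{equation}
We let $\cR_0$ be the set of rectangular metrics in $\cR$.
\end{defn*}

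The rectangles $\Phi(\theta,R)$ are flat and totally geodesic. By \eqref{rect}, $\Phi(\theta+\pi e_j,R)$ is the smooth continuation of $\Phi(\theta,R)$ across side $j$. Thus the four rectangles with parameters in $\theta+\pi\Z^2$ form a closed flat surface. It is not orientable since $e_1+e_2+e_4\in2\Z^2$. This proves part b) of the theorem. Part a) is the following.

\begin{lem}
A metric in $\cR$ with an effective isometric action of $\gT$ is rectangular.
\end{lem}

\begin{proof}
By \cite{OR} the orbit space is a disc whose boundary consists of $\chi(M)=4$ arcs, separated by the fixed points. The action is free over the interior. Over each arc lies a two-sphere fixed by a circle, and the generators of adjacent circles form a basis of $\Z^2$. Up to sign the generators are therefore $(1,0),(0,1),(1,p),(q,1)$ with $1-pq=\pm1$. Two of the spheres have self-intersection $\pm p$ and $\pm q$. They are homologically non-trivial, as each meets its neighbors transversely in one point. The intersection form is definite, so $pq\neq0$ and hence $pq=2$. After relabeling and changing signs, the generators are $e_1,\dots,e_4$.

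The orbit space has non-negative curvature, geodesic sides and four right angles. By Gauss--Bonnet it is a flat rectangle $R$. O'Neill's formula and $\sec\ge0$ now show that the horizontal distribution is integrable. The closure of a leaf is a distance preserving section $\sigma\colon R\to M$. It maps segments to geodesics, and at a corner its two sides are tangent to the two weight planes. So $\Phi(\theta,\cdot)=\theta\cdot\sigma$ has the form \eqref{rect}.
\end{proof}

\begin{lem}\label{basic}
\begin{enumerate}
\item[a)] For a rectangular metric, $\exp_{p_c}\iota_c$ is a diffeomorphism from the polydisc $\{|z|<a,\ |w|<b\}$ onto an open set, and these four sets cover $M$. The gradients of $|z|$ and $|w|$ are the orthonormal coordinate fields of the rectangles.
\item[b)] $\cR_0$ is closed in $\cR$.
\end{enumerate}
\end{lem}

\begin{proof}
The geodesic from $p_c$ to a point of the polydisc continues to minimize beyond that point. This gives the first two claims. The squared distance from $p_c$ is $\rho_j^2+\rho_l^2$. Over the interior of $R$ it is smooth and its gradient is tangent to the rectangles. Since $s$ and $t$ are affine combinations of these four functions, a) follows.

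The numbers $a,b$ lie between the injectivity radius and the diameter, because a circle of geodesics joins any two adjacent corners. Along a convergent sequence of rectangular metrics, the data $a,b,p_c,\iota_c$ therefore subconverge with $a,b>0$. All conditions in the definition pass to the limit.
\end{proof}

\section{A linear problem on the torus}\label{sec:lin}

Let $\fE$ be the three dimensional space of Killing fields of the plane. For each side $j$ of $R$ we split $\fE=\fE_j^0\oplus\fE_j^1$. Here $\fE_j^0$ consists of the translations parallel to the side, and $\fE_j^1$ is spanned by the translation normal to the side and the rotations about its points. A function $d=d^0+d^1\colon\gT\to\fE_j^0\oplus\fE_j^1$ is \emph{admissible for side $j$} if
\[
e_jd^0=0\qquad\text{and}\qquad(e_j^2+1)d^1=0 .
\]
Let $\cK$ be the space of quadruples $d=(d_1,\dots,d_4)$ such that $d_j$ is admissible for side $j$ and $\sum d_j=0$.

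We order the corners cyclically as $12,14,34,32$. Each side $j$ then joins a corner $c$ to its successor $c'$. Given functions $h_c\colon\gT\to\fE$, put $d_j=h_c-h_{c'}$. This is an element of $\cK$ in the following two cases.
\begin{enumerate}
\item[(i)] Each $h_c$ is admissible for both sides at $c=jl$. This means that $h_c=f_1\partial_s+f_2\partial_t+f_3\Omega_c$, where $\Omega_c$ is the rotation about $c$, $f_1$ is a real linear function of $e^{i\theta_j}$, $f_2$ is a real linear function of $e^{i\theta_l}$, and $f_3$ is real bilinear in the two.
\item[(ii)] $h_c$ is the displacement of the corner $c$ under a change of $a$ and $b$.
\end{enumerate}

\begin{lem}\label{kernel}
The elements in \emph{(i)} and \emph{(ii)} span $\cK$. In particular $\cK$ is finite dimensional.
\end{lem}

\begin{proof}
We complexify and consider one Fourier mode $e^{i\ml m,\theta\mr}$ at a time. Put $m_j=\ml m,e_j\mr$. The coefficient of $d_j$ lies in the space $V_j$ which equals $\fE_j^0$ if $m_j=0$, equals $\fE^1_j$ if $|m_j|=1$, and is zero otherwise. We have to determine the kernel of the sum map $\bigoplus V_j\to\fE$. The elements in (i) are those which come from intersections of adjacent $V_j$.

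For $m=0$ the kernel is given by (ii). If the non-zero spaces belong to at most two adjacent sides, the kernel is their intersection. Otherwise $|m_j|\le1$ on two opposite sides. Since $m_1=m_4-m_2$ and $m_3=m_4+m_2$, for $m\ne0$ this leaves, up to reflections of $R$, only two cases:
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|}
\hline
$(|m_1|,\dots,|m_4|)$ & $\dim V_j$ & kernel & adjacent intersections\\
\hline\hline
$(1,0,1,1)$ & $2,1,2,2$ & dimension $4$ & $\partial_s,\ \partial_s,\ \Omega_{34},\ \Omega_{14}$\\
\hline
$(0,1,2,1)$ & $1,2,0,2$ & dimension $2$ & $\partial_t,\ \partial_t$\\
\hline
\end{tabular}
\end{center}
In both cases $\bigcap V_j=0$. Hence the direct sum of the adjacent intersections injects into the kernel, and it fills the kernel by dimension.
\end{proof}

We fix side lengths $a_0,b_0$ and let $\Pi$ be the $L^2$ projection onto the corresponding space $\cK$. The Sobolev norm of order $r$ on $\gT$ is denoted by $\|\cdot\|_r$.

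\begin{lem}\label{elliptic}
There is a constant $C$ with the following property. Let $(a,b)$ be close to $(a_0,b_0)$, and let $Z_j$ be vector fields on $\gT$ which are $C^\infty$ close to $e_j$. If $d$ satisfies
\begin{equation}\label{adm}
Z_jd_j^0=0,\qquad(Z_j^2+1)d_j^1=0,\qquad\Pi d=0,
\end{equation}
then $\|d\|_{-2}\le C\|\sum d_j\|_{L^1}$. Moreover $|\int_\gT d_j^1|\le\varepsilon\|d\|_{-2}$, where $\varepsilon\to0$ as $Z_j\to e_j$.
\end{lem}

\begin{proof}
For $(a,b)=(a_0,b_0)$ and arbitrary $d$ we claim that
\[
\|d\|_{-2}\le C\Bigl(\bigl\|\textstyle\sum d_j\bigr\|_{-2}+\sum\|e_jd_j^0\|_{-3}+\sum\|(e_j^2+1)d_j^1\|_{-4}+\|\Pi d\|\Bigr).
\]
Indeed, the $e_j$ are pairwise linearly independent. So for large $m$, at least three of the $|m_j|$ are comparable to $|m|$. The corresponding three Fourier coefficients are controlled by the second and third term, and the remaining one by the first. On the finitely many other modes, the right hand side is a norm.

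Replacing $e_j$ by $Z_j$ and $(a_0,b_0)$ by $(a,b)$ changes the right hand side by a small multiple of $\|d\|_{-2}$. Since $L^1\subset H^{-2}$, the first claim follows. For the second, integrate by parts in $\int d_j^1=\int(e_j^2+1)d_j^1=\int(e_j^2-Z_j^2)d_j^1$.
\end{proof}

\section{Corner charts}\label{sec:charts}

Fix a rectangular metric $g_0$ with side lengths $a_0,b_0$. Let $g$ be any metric $C^\infty$ close to $g_0$, and let $(a,b)$ be close to $(a_0,b_0)$.

\subsection{The charts}
At a corner $c=jl$ choose a point $p$ and a $g$-isometry $\iota\colon\C^2\to T_pM$ close to $(p_c,\iota_c)$. The geodesics from $p$ tangent to $\iota(0\times\C)$ sweep out a disc $S_j$, and those tangent to $\iota(\C\times0)$ sweep out a disc $S_l$. Trivialize the normal bundles of these discs by $\iota$ and normal parallel transport along the rays. Let $z\in\C$ and $w\in\C$ be the normal components of the inverses of the normal exponential maps of $S_j$ and $S_l$.

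For the initial data, $(z,w)$ are the coordinates of Lemma~\ref{basic}~a), since the coordinate fields of a rectangle are parallel along it. In general $(z,w)$ is therefore a chart on $|z|\le\frac45a_0$, $|w|\le\frac45b_0$, which depends continuously on the data in the $C^\infty$ topology. We use polar coordinates
\[
z=xe^{i\theta_j},\qquad w=ye^{i\theta_l},
\]
and include the faces $x=0$ and $y=0$ in their domain. Thus $x$ and $y$ are the distances from $S_j$ and $S_l$. Put
\[
X=\nabla x,\qquad Y=\nabla y,\qquad k=\ml X,Y\mr,\qquad W=[X,Y].
\]

\begin{lem}\label{corner}
The fields $X$ and $Y$ are smooth in $(\theta,x,y)$ up to the faces, and
\[
X=\partial_x+k\,\partial_y+A\,\partial_{\theta_l},\qquad Y=\partial_y+k\,\partial_x+B\,\partial_{\theta_j}.
\]
On $x=0$ we have $k=0$ and $B=\frac12\partial_x\partial_{\theta_j}k$. On $y=0$ we have $k=0$ and $A=\frac12\partial_y\partial_{\theta_l}k$. Furthermore
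\begin{equation}\label{oneill}
\tfrac12(XY+YX)k=-P+\tfrac14|\nabla k|^2,\qquad\text{where}\quad P=\ml R(X,Y)Y,X\mr+\tfrac34|W|^2 .
\end{equation}
\end{lem}

\begin{proof}
Clearly $Xx=1$ and $X\theta_j=0$. The field $xX=\nabla(x^2/2)$ is smooth on $M$ and vanishes on $S_j$. It is tangent to $S_l$, because $S_l$ consists of geodesics normal to $S_j$. Hence $(xX)w$ vanishes on both $z=0$ and $w=0$, and so $Xw$ is $y$ times a smooth function of $(\theta,x,y)$. Together with the same argument for $Y$, this gives the smoothness and the vanishing of $k$.

Along $S_j$ the field $Y$ is tangent to the rays, and our normal frame is parallel along them. Therefore $Yz=Hz+O(|z|^2)$, where $H$ is the restriction of the Hessian of $y$ to the normal plane. With $\zeta=e^{i\theta_j}$ we get $\partial_xk=\ml H\zeta,\zeta\mr$ and $B=\ml H\zeta,i\zeta\mr$ on $x=0$. The formula for $B$ follows since $H$ is symmetric, and the one for $A$ is proved in the same way.

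Finally put $U=\nabla_YX$ and $V=\nabla_XY$. Hessians are symmetric, so $\nabla k=U+V$, while $W=V-U$. We have $Yk=\operatorname{Hess}x\,(Y,Y)$, and the Riccati equation for $x$ gives
\[
XYk=-\ml R(X,Y)Y,X\mr-|U|^2+2\ml U,V\mr .
\]
Averaging with the corresponding formula for $YXk$ yields \eqref{oneill}.
\end{proof}

For $k=0$, equation \eqref{oneill} is O'Neill's formula for the submersion $(x,y)$. For the initial data $k=A=B=0$.

\subsection{Comparison along a side}
Each chart defines a map $\pi_c$ to the $(s,t)$ plane, by the condition that $x$ and $y$ are the distances from the sides $j$ and $l$ of $R=[0,a]\times[0,b]$. For instance $\pi_{12}=(x,y)$ and $\pi_{14}=(x',b-y')$, where primes refer to the chart at the corner $14$.

We compare these two charts on the \emph{strip} $x\le\frac34a$, $\frac14b\le y\le\frac34b$. There the functions
\[
F=\tfrac12(x^2-x'^2),\qquad v=y+y'-b
\]
are smooth on $M$. Put $u=\partial_xF|_{x=0}$, and define functions on $\gT$ by evaluating at $x=0$, $y=b/2$:
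\[
\alpha=u,\qquad\omega=\partial_yu,\qquad\beta=v .
\]
Since $F$ and $v$ are smooth in $z$, the functions $\alpha,\omega$ are linear in $e^{i\theta_1}$, and $\beta$ is independent of $\theta_1$. Hence
\begin{equation}\label{dj}
\tilde d_1=\bigl(\alpha+\omega\,(t-b/2)\bigr)\partial_s+(\beta-\omega s)\,\partial_t
\end{equation}
is admissible for side $1$. Applying the same construction to any side $j$, after reflecting $R$ or exchanging the axes, compares $\pi_c$ with $\pi_{c'}$ and yields a function $\tilde d_j$ admissible for side $j$. It is expressed in the angular coordinate of the chart at $c$.

The angular coordinates of different charts need not agree. Identify the torus $\pi_{12}=(a/2,b/2)$ with $\gT$ by means of the chart at $12$. The angular coordinate of the chart at $c$ restricts to a diffeomorphism $\tau_c$ of this torus, close to the identity. Put $d_j=\tilde d_j\circ\tau_c$ and $Z_j=\tau_c^*e_j$. Then the first two equations in \eqref{adm} hold. The third can be arranged as well.

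\begin{lem}\label{choice}
Let $g_n\to g_0$. For large $n$ one can choose $(a,b)$ and the four pairs $(p,\iota)$, converging to the data of $g_0$, such that $\Pi d=0$.
\end{lem}

\begin{proof}
We vary $a$ and $b$, move each $p_c$ in a direction $\iota_c(\xi_1,\xi_2)$, and rotate each $\iota_c$ by a skew symmetric map $L$ which exchanges the two factors of $\C^2$. Orthonormalizing the frames with respect to $g$, we obtain a map $\lambda\mapsto\Pi d(g,\lambda)\in\cK$ on a finite dimensional parameter space. It depends continuously on $g$, and $d(g_0,0)=0$.

We compute its derivative at $\lambda=0$ for $g_0$. The rays of $S_j$ vary by Jacobi fields $J$, and by the first variation formula $x$ changes by $-\ml J,X\mr$. Along a ray, $X$ is parallel and $R(X,Y)Y=0$, so $\ml J,X\mr$ is affine in $y$. With $\zeta=e^{i\theta_j}$ and $\zeta'=e^{i\theta_l}$ we find
\[
\dot x=-\ml\xi_1,\zeta\mr-y\ml L\zeta',\zeta\mr,\qquad\dot y=-\ml\xi_2,\zeta'\mr+x\ml L\zeta',\zeta\mr .
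\]
Thus $\dot\pi_c$ is an arbitrary function $h_c$ of type (i), and changing $a,b$ gives type (ii). Since $\dot d_j=\dot\pi_c-\dot\pi_{c'}$, the derivative maps onto $\cK$ by Lemma~\ref{kernel}. Restrict to a subspace on which it is an isomorphism. The claim then follows from invariance of the mapping degree on small balls.
\end{proof}

\section{Openness}\label{sec:open}

Let $g_n\in\cR$ converge to a rectangular metric $g_0$. We have to show that $g_n$ is rectangular for large $n$. Choose the charts as in Lemma~\ref{choice}, and drop $n$ from the notation. Let $Q=[0,\frac34a]\times[0,\frac34b]$, and put
\[
\delta=\sum_{\text{corners}}\ \sup_{\gT\times Q}\bigl(|k|+A^2+B^2\bigr)+\sum_{\text{strips}}\sup\bigl(|F|+|v|\bigr),\qquad
\eta=\sum_{\text{corners}}\int_{\gT\times Q}P\,d\theta\,dx\,dy .
\]
Then $\delta\to0$. The curvature assumption enters only through the inequality $P\ge\frac34|W|^2$. We first show that $\delta=0$ for large $n$. Suppose not, and pass to a subsequence with $\delta>0$.

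\subsection{Orders of magnitude}
For a sequence of functions $f$ which is bounded in $C^\infty$, we write $f=O_p$ if $\|f\|_{C^m}\le C_{m,\gamma}\,\delta^{p-\gamma}$ for all $m$ and all $\gamma>0$. We use the same notation for sequences of numbers. By the interpolation inequalities it suffices to have such a bound for a single norm, such as $C^0$, $L^1$, $L^2$ or $H^{-2}$.

Orders add under products. They are preserved by differentiation and integration, and by division by $x$ or $y$ when the quotient is smooth. If $f=O_p$, then changing its argument by $O_q$ changes $f$ by $O_{p+q}$. All our functions are bounded in $C^\infty$ on a fixed larger domain. So by Taylor's formula the estimates remain valid at points whose distance from $\gT\times Q$ is $O_1$, and we use this without further mention.

By definition $k,F,v,d=O_1$, and $X=\partial_x+O_{1/2}$, $Y=\partial_y+O_{1/2}$. Our aim is to show that $\delta=O_{3/2}$, which is absurd.

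\subsection{The corners}
Since $k$ is divisible by $xy$, we have $|\nabla k|^2=O_2$. Hence \eqref{oneill} gives $\partial_x\partial_yk=-P+O_{3/2}$, and therefore
\begin{equation}\label{kint}
k(\theta,x,y)=-\int_0^x\!\!\int_0^yP+O_{3/2}.
\end{equation}
In particular $k\le O_{3/2}$ and $\|k\|_{L^1}\le C\eta+O_{3/2}$.

\subsection{The sides}
We claim that on the strip along side $1$
\begin{equation}\label{side}
F=x\bigl(\alpha+\omega\,(y-b/2)\bigr)+O_{3/2},\qquad v=\beta-\omega x+r+O_{3/2},
\end{equation}
where $r$ is a smooth function with $\|r\|_{L^1}\le C\eta+O_{3/2}$.

We have $\nabla(x'^2/2)=xX-\nabla F$ and $\nabla y'=-Y+\nabla v$. Computing the norms of these two vectors and their inner product gives
\[
xXF-F=\tfrac12|\nabla F|^2,\qquad Yv=\tfrac12|\nabla v|^2,\qquad xXv+YF=xk+x'k'+\ml\nabla F,\nabla v\mr .
\]
The first equation says that $x\partial_xF-F=O_{3/2}$. Thus $F|_{x=0}$ and $\partial_x^2F$ are $O_{3/2}$, and $F=xu+O_{3/2}$. The second says that $\partial_yv=O_{3/2}$.

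In the third equation, $G=x'k'=\ml\nabla(x'^2/2),\nabla y'\mr$ is smooth on the strip as a function on $M$. Since $k'$ vanishes for $x'=0$, we have $|G|\le x'^2O_1$ and $|\nabla G|\le x'O_1$. On $x=0$ we also have $x'=|\nabla F|\le O_1$. Hence
\[
G=xh+O_2,\qquad\text{where}\quad h=\frac{G-G|_{x=0}}x=O_1\quad\text{and}\quad h|_{x=0}=O_2 .
\]
Dividing the third equation by $x$, we obtain
\[
\partial_xv+\partial_yu=k+h+O_{3/2}.
\]
Differentiating in $y$ and setting $x=0$ gives $\partial_y^2u=O_{3/2}$. So \eqref{side} holds with $r=\int_0^x(k+h)$.

It remains to estimate $h$ in $L^1$. For $x\le\delta^{1/4}$ we have $|h|\le xO_1+O_2$, and this region contributes $O_{3/2}$. For $x\ge\delta^{1/4}$ the ratio $x'/x$ tends to $1$ uniformly, so $|h|\le2|k'|+O_{3/2}$. In this region the coordinate measures of both charts are comparable to $d\mathrm{vol}/x$. Thus \eqref{kint}, applied to $k'$, gives $\|h\|_{L^1}\le C\eta+O_{3/2}$. This proves \eqref{side}. The same holds along the other three sides.

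\subsection{The center}
On the region $\pi_{12}\in[\frac14a,\frac34a]\times[\frac14b,\frac34b]$ all four charts are defined. We use the coordinates $(\theta,s,t)$ of the chart at $12$. Here $\pi_c=(s,t)+O_1$ for every $c$, so the fields $X,Y$ of every chart equal $\pm\partial_s,\pm\partial_t$ up to $O_{1/2}$. It follows that the angular coordinate of the chart at $c$ is $\tau_c(\theta)+O_{1/2}$. Since $x-x'=F/x+O_2$, equations \eqref{dj} and \eqref{side} give, for each side $j$,
\begin{equation}\label{match}
\pi_c-\pi_{c'}=d_j(\theta)(s,t)+r_j+O_{3/2}.
\end{equation}
The vector $r_j$ is parallel to side $j$, and $\|r_j\|_{L^1}\le C\eta+O_{3/2}$.

The four left hand sides add up to zero. Integrating the length of a Killing field over the central rectangle defines a norm on $\fE$. Therefore $\|\sum d_j\|_{L^1}\le C\eta+O_{3/2}$, and Lemma~\ref{elliptic} yields
\begin{equation}\label{dest}
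\|d\|_{-2}\le C\eta+O_{3/2}.
\end{equation}

We now take the curl of \eqref{match}. For $V=(V^s,V^t)$ put
\[
\rot V=\partial_tV^s-\partial_sV^t,\qquad\sh V=\partial_tV^s+\partial_sV^t .
\]
Let $K_c=\ml\nabla\pi_c^s,\nabla\pi_c^t\mr$. This equals $k_c$ at the corners $12$ and $34$, and $-k_c$ at the other two. Expanding the inner product shows that $\sh(\pi_c-\pi_{c'})=K_c-K_{c'}+O_{3/2}$, whereas $\sh d_j=0$. Since $r_j$ is parallel to side $j$, we have $\rot r_j=-\sh r_j$ for $j=1,3$ and $\rot r_j=\sh r_j$ for $j=2,4$. Hence, up to $O_{3/2}$,
\[
\sum_j\rot r_j=-(K_{12}-K_{14})+(K_{14}-K_{34})-(K_{34}-K_{32})+(K_{32}-K_{12})=-2\sum_ck_c .
\]
The essential point is that all four $k_c$ appear with the same sign. We conclude that
\[
2\sum_ck_c(\theta,s,t)=\sum_j\rot d_j^1(\theta)+O_{3/2}.
\]
Fix a corner $c$, let $(s,t)$ be the vertex of the central rectangle farthest from $c$, and integrate over $\gT$. By \eqref{kint}, the term $k_c$ accounts for the whole integral of $P$ over $\gT\times Q$ in that chart, and the other three terms have the same sign up to $O_{3/2}$. Summing over $c$ and using the second part of Lemma~\ref{elliptic} and \eqref{dest}, we get
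\[
\eta\le C\varepsilon\|d\|_{-2}+O_{3/2}\le C\varepsilon\eta+O_{3/2}.
\]
Since $\varepsilon\to0$, it follows that $\eta=O_{3/2}$.

By \eqref{kint}, \eqref{dest} and \eqref{side}, the functions $k,d,r,F,v$ are now all $O_{3/2}$. In each chart $XB=W\theta_j$ and $|xW\theta_j|\le C|W|$. From $\frac34|W|^2\le P$ we see that $x\,XB$ is $O_{3/4}$ in $L^2$, and so $XB=O_{3/4}$. Hence $\partial_xB=XB+O_1=O_{3/4}$. The boundary condition in Lemma~\ref{corner} then gives $B=O_{3/4}$, and likewise $A=O_{3/4}$. Altogether $\delta=O_{3/2}$, a contradiction.

\subsection{Recovering the rectangles}
Thus $\delta=0$ for large $n$. In each chart $k=0$, $X=\partial_x$ and $Y=\partial_y$. So $\nabla k=W=0$, which means $\nabla_XY=\nabla_YX=0$. The surfaces $\theta=\text{const}$ are therefore flat and totally geodesic.

The sets $x<\frac23a$, $y<\frac23b$ of the four charts cover $M$, and on their overlaps the maps $\pi_c$ agree. They define a $1$-Lipschitz map $\pi\colon M\to R$. Over the interior of $R$ it is a Riemannian submersion with integrable horizontal distribution. The closure of each leaf is a distance preserving section of $\pi$, and these sections cover $M$. Near each corner a section is given by the right hand side of \eqref{rect} for some constant angle. It maps segments to geodesics, so this formula holds on all of $R$.

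We obtain four identifications of the space of leaves with $\gT$, one for each corner, which are close to each other. It remains to show that they differ by translations, since these can be absorbed into the $\iota_c$.

The leaves which share a given side $j$ form a circle, parametrized by their unit normals to that side. These normals are parallel along the side, and parallel transport preserves angles. So both corners of side $j$ induce the same unit speed rotation of these circles. Let $Z_j$ be its generator on the space of leaves. At each corner $jl$, the fields $Z_j,Z_l$ are coordinate fields and hence commute. In the coordinates of the corner $12$ we therefore have $Z_1=\partial_1$, $Z_2=\partial_2$ and
\[
Z_3=f_1(\theta_1)\partial_1+f_2(\theta_1)\partial_2,\qquad Z_4=f_3(\theta_2)\partial_1+f_4(\theta_2)\partial_2,
\]
with $(f_1,\dots,f_4)$ close to $(1,2,1,1)$. The equation $[Z_3,Z_4]=0$ reads
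\[
f_2f_3'=f_3f_1',\qquad f_2f_4'=f_3f_2' .
\]
Evaluating at critical points of $f_3$ and of $f_4$ shows that $f_1$ and $f_2$ are constant, and then so are $f_3$ and $f_4$. The flows have period $2\pi$, so the constants are integers, and $Z_j=e_j$ for all $j$. The four identifications thus differ by translations, and $g_n$ is rectangular. This completes the proof of the theorem. The corollary follows at once.

\section*{Final Remarks}
The topology of $M$ was used through the weights $e_j$. The torus invariant metrics with $\sec\geq0$ on $\Sph^2\times\Sph^2$ and $\CP^2\#\overline{\CP}{}^2$ also have a flat rectangle as orbit space. There, however, two opposite sides have the same isotropy circle, and Lemma~\ref{elliptic} fails. For $\Sph^2\times\Sph^2$ the theorem itself fails, by \cite{BH}.

Since rectangular metrics have a flat plane at every point, a positively curved metric on $\CP^2\#\CP^2$ would have to lie in a new component of $\cR$. It is natural to ask whether $\cR_0=\cR$. This would make $\CP^2\#\CP^2$ a simply connected manifold which admits non-negative but not positive sectional curvature.

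\end{document}
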